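\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The parity of the partition function]{A two-variable analogue of Euler's recurrence\\ and the parity of the partition function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the partition function $p(n)$ takes each parity for
$\gg X^{3/4}/(\log X)^2$ integers $n\le X$. The earlier lower bounds known to
us have size $X^{1/2+o(1)}$. More generally, $p(n)$ modulo $2$ differs at least
this often from any given periodic sequence. The proof rests on a recurrence
modulo $2$, attached to a factorization $24n-1=ab$, which has about $n^{1/4}$
terms where Euler's recurrence has about $n^{1/2}$. The same bounds hold for the
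numbers of partitions with rank $0$ and with crank $0$, and for the
coefficients of Klein's $j$-function.
\end{abstract}

\maketitle

\section{Introduction}

Write $p(n)$ for the number of partitions of $n$, with $p(n)=0$ for $n<0$.
Ramanujan's congruences state that
\begin{equation}\label{ram}
5\mid p(5n+4),\qquad 7\mid p(7n+5),\qquad 11\mid p(11n+6).
\end{equation}
Dyson \cite{D1} conjectured, and Atkin and Swinnerton-Dyer \cite{ASD} proved,
that the first two are explained by the \emph{rank} of a partition, its largest
part minus its number of parts. The \emph{crank} of Andrews and Garvan
\cite{AG} explains all three.

There is no congruence like \eqref{ram} modulo $2$ \cite{Ra}, but the symmetries
of the rank and the crank give the parity of $p(n)$ a combinatorial meaning.
Conjugation changes the sign of the rank. In their study of Dyson's symmetries,
Berkovich and Garvan \cite{BG} found an involution, pseudo-conjugation, which
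changes the sign of the crank for $n>1$. They also showed that the two
involutions have the same number $s(n)$ of fixed points. If $N(0,n)$ and $M(0,n)$
count the partitions of $n$ with rank $0$ and with crank $0$, it follows that
\begin{equation}\label{fixed}
p(n)\equiv N(0,n)\equiv M(0,n)\equiv s(n)\pmod 2,\qquad n>1 .
\end{equation}

How often are these numbers odd? Let $\mathcal E(X)$ and $\mathcal O(X)$ count
the $n\le X$ for which $p(n)$ is even and odd, respectively. Parkin and Shanks
\cite{PS} conjectured that both are asymptotic to $X/2$. Kolberg \cite{Ko} had
shown that both are unbounded. Nicolas, Ruzsa and S\'ark\"ozy \cite{NRS} proved
that $\mathcal E(X)\gg\sqrt X$, and in an appendix to their paper Serre proved
that $\mathcal E(X)/\sqrt X\to\infty$. Ahlgren \cite{Ah} obtained
$\mathcal O(X)\gg\sqrt X/\log X$. The bounds
\begin{equation}\label{old}
\mathcal E(X)\gg \sqrt X\,\log\log X,\qquad
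\mathcal O(X)\gg \frac{\sqrt X}{\log\log X}
\end{equation}
are due to Bella\"\i che and Nicolas \cite{BN} and to Bella\"\i che, Green and
Soundararajan \cite{BGS}, respectively. More recently Ono \cite{On} studied the
parity of $p(n)$ along quadratic progressions. We know of no earlier bound, for
either parity, with an exponent larger than $1/2$.

To see where this exponent comes from, recall that Euler's pentagonal number
theorem is equivalent to the recurrence
\begin{equation}\label{euler}
\sum_{j\in\Z}(-1)^j\,p\Bigl(n-\frac{j(3j-1)}2\Bigr)=0,\qquad n>0 .
\end{equation}
For a positive proportion of the $n\le X$ this sum has an odd number of nonzero
terms, and then one of them is even. A given value of $p$ enters only
$O(\sqrt X)$ of the sums, so $\mathcal E(X)\gg\sqrt X$. The proofs of \eqref{old}
use other theta series, and evaluate the resulting sums by means of modular
forms. But those sums still have $X^{1/2+o(1)}$ terms.

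We will show that much shorter recurrences exist modulo $2$. Here is a special
case. Suppose that
\[
24n-1=ab,
\]
where $a\equiv7$ and $b\equiv17\pmod{24}$ are primes, $1/23<a/b<23$, and
$(a+b)/24$ is not an odd square. Write $b=u^2+16v^2$. Then
\begin{equation}\label{special}
\sum_{k=1,3,5,\dots}\bigl(p(n-ak^2)+p(n-bk^2)\bigr)\equiv v\pmod 2 .
\end{equation}
This sum has only $O(n^{1/4})$ nonzero terms. For example,
\begin{align*}
24\cdot53-1&=31\cdot41, & 41&=5^2+16\cdot1^2, & p(22)+p(12)&=1002+77,\\
24\cdot115-1&=31\cdot89, & 89&=5^2+16\cdot2^2, & p(84)+p(26)&=26543660+2436 .
\end{align*}
From the general form of \eqref{special} we deduce our main result.

\begin{theorem}\label{main}
Let $\eps:\Z\to\{0,1\}$ have period $T$. There is a constant $c_T>0$ such that,
for all sufficiently large $X$,
\begin{equation}\label{mainbound}
\#\{1\le n\le X:\ p(n)\not\equiv\eps(n)\ (\mathrm{mod}\ 2)\}
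\ \ge\ c_T\,\frac{X^{3/4}}{(\log X)^2}.
\end{equation}
In particular,
\[
\mathcal E(X)\gg\frac{X^{3/4}}{(\log X)^2}
\qquad\text{and}\qquad
\mathcal O(X)\gg\frac{X^{3/4}}{(\log X)^2}.
\]
\end{theorem}

By \eqref{fixed}, the theorem applies equally to $N(0,n)$, $M(0,n)$ and $s(n)$.
It does not give positive density, so the Parkin--Shanks conjecture is not
settled here.

Several ingredients of the proof are known. Replacing the partition generating
function, modulo $2$, by a modular form of integral weight is a standard device.
Congruences which express $p(n)$ on a progression through powers of this
generating function were studied by Judge, Keith and Zanello \cite{JKZ,JZ}, and
are closely related to our \S2. The result of Appendix A is part of the
replicability of $j^{1/3}$ described by Conway and Norton \cite{CN}. The
identity \eqref{kernel} below is an analogue of the generating function for
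Faber polynomials used by Asai, Kaneko and Ninomiya \cite{AKN}. The new step is
to observe that the denominator of this generating function is lacunary modulo
$2$, and to count in both of its variables at once.

In \S2 we expand the Hecke images of the partition generating function in powers
of that function. In \S3 we derive the general recurrence and evaluate its right
side. Theorem \ref{main} is proved in \S4. In \S5 we treat the $j$-function, and
\S6 lists some open questions. Appendix A contains the only argument that
requires modular transformations.

\section{Hecke images of the partition generating function}

In this section and the next, all series lie in the field $\F_2((y))$, and $k$
always denotes a \emph{positive odd} integer. Put
\begin{equation}\label{theta}
\theta=y\prod_{m\ge1}(1-y^{24m}).
\end{equation}
Euler's pentagonal number theorem and Jacobi's identity for
$\prod(1-q^m)^3$ give
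\begin{equation}\label{lac}
\theta=\sum_{\substack{l\ge1\\ \gcd(l,6)=1}}y^{l^2},
\qquad
\theta^3=\sum_k y^{3k^2}.
\end{equation}
In characteristic $2$, squaring a series replaces $y$ by $y^2$. Hence
\begin{equation}\label{th24}
\theta^{24}=\sum_k y^{24k^2}.
\end{equation}
Define $c(N)=p\bigl((N+1)/24\bigr)$ if $N\equiv-1\pmod{24}$, and $c(N)=0$
otherwise, so that
\[
\theta^{-1}=\sum_{N\ge-1}c(N)y^N .
\]
For a positive integer $a$ prime to $6$, let
\begin{equation}\label{Udef}
U_a=y^{-a}+\sum_{b\ge1}C(a,b)\,y^b,
\qquad
C(a,b)=\sum_{d\mid\gcd(a,b)}c(ab/d^2).
\end{equation}
Thus $U_a$ is the image of $\theta^{-1}$ under the $a$th Hecke operator of
integral weight. The following fact is proved in Appendix A.

\begin{proposition}\label{poly}
If $\gcd(a,6)=1$, then $U_a$ is a polynomial in $\theta^{-1}$ with coefficients
in $\F_2$.
\end{proposition}

This polynomial can be written down. For $i\ge0$ and $a\in\Z$, let $t_i(a)\in\F_2$
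be the coefficient of $y^a$ in $\theta^i$. By \eqref{theta},
\begin{equation}\label{supp}
t_i(a)=0\quad\text{unless}\quad i\le a\ \text{ and }\ i\equiv a\pmod{24}.
\end{equation}
We now show that
\begin{equation}\label{faber}
U_a=\sum_{i\ge0}t_i(a)\,\theta^{-i}.
\end{equation}

First, $\theta^i$ has no constant term for any integer $i\ne0$. Indeed, write
$i=2^em$ with $m$ odd. Only odd exponents occur in $\theta^m$, and $\theta^i$ is
obtained from $\theta^m$ by replacing $y$ by $y^{2^e}$.

By Proposition \ref{poly} we may write $U_a=\sum_{i\ge0}\lambda_i\theta^{-i}$.
By what was just proved, $\lambda_i$ is the constant term of $\theta^iU_a$. Since
$U_a=y^{-a}+O(y)$ and $\theta^i$ is a power series, this constant term is
$t_i(a)$. This proves \eqref{faber}.

For $a<0$ we put $U_a=0$. Then \eqref{faber} holds for these $a$ as well.

\section{A two-variable analogue of Euler's recurrence}

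Let $a>0$ be prime to $6$, and let $\rho$ be its least positive residue modulo
$24$. Comparing coefficients in $\theta^{i+24}=\theta^i\theta^{24}$ and using
\eqref{th24}, we find that
\[
\sum_k t_i(a-24k^2)=t_{i+24}(a).
\]
Together with \eqref{supp} and \eqref{faber} this gives
\[
\sum_kU_{a-24k^2}
=\sum_{i=\rho,\rho+24,\dots}t_{i+24}(a)\,\theta^{-i}
=\theta^{24}\bigl(U_a-t_\rho(a)\,\theta^{-\rho}\bigr).
\]
Therefore
\begin{equation}\label{rec}
\theta^{24}\,U_a+\sum_kU_{a-24k^2}=t_\rho(a)\,\theta^{24-\rho}.
\end{equation}
If we multiply by $z^a$ and sum over $a\equiv\rho\pmod{24}$, this becomes
\begin{equation}\label{kernel}
\bigl(\theta(y)^{24}+\theta(z)^{24}\bigr)\sum_{a\equiv\rho}U_a(y)\,z^a
=\theta(z)^\rho\,\theta(y)^{24-\rho}.
\end{equation}
Thus a two-variable series built from values of $p$ is multiplied by a sum of
two one-variable theta series. The point is that this multiplier has only
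$O(\sqrt x)$ terms with both exponents at most $x$, whereas the values $p(n)$
involved reach $n\asymp x^2$.

Extracting the coefficient of $y^b$ from \eqref{rec}, we obtain the general
recurrence.

\begin{theorem}\label{recthm}
Let $a,b$ be positive integers with $a\equiv\rho$ and $b\equiv-\rho\pmod{24}$,
where $0<\rho<24$ and $\gcd(\rho,6)=1$. Then
\begin{multline}\label{general}
\sum_{24k^2<a}C(a-24k^2,b)+\sum_{24k^2<b}C(a,b-24k^2)\\
\equiv t_\rho(a)\,t_{24-\rho}(b)+\delta(a,b)\pmod2 .
\end{multline}
Here $k$ runs over positive odd integers, and $\delta(a,b)$ is $1$ if $(a+b)/24$
is an odd square and $0$ otherwise.
\end{theorem}

The term $\delta(a,b)$ is the contribution of $y^{-a}$ to $\theta^{24}U_a$.

From now on we take $\rho=7$. Let $a\equiv7$ and $b\equiv17\pmod{24}$ be
positive. We call the pair $(a,b)$ \emph{regular} if $\delta(a,b)=0$ and
\begin{align*}
\gcd(a-24k^2,b)&=1\quad\text{whenever }24k^2<a,\\
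\gcd(a,b-24k^2)&=1\quad\text{whenever }24k^2<b .
\end{align*}
For a function $f:\Z\to\Z$ put
\begin{equation}\label{Sdef}
S_f(a,b)=\sum_{24k^2<a}f(n-bk^2)+\sum_{24k^2<b}f(n-ak^2),
\qquad n=\frac{ab+1}{24}.
\end{equation}
Note that
\begin{equation}\label{index}
\begin{aligned}
24(n-bk^2)-1&=(a-24k^2)\,b,\\
24(n-ak^2)-1&=a\,(b-24k^2).
\end{aligned}
\end{equation}
For a regular pair, each $C$ in \eqref{general} is a single value of $p$, and so
\begin{equation}\label{regular}
S_p(a,b)\equiv t_7(a)\,t_{17}(b)\pmod 2 .
\end{equation}

It remains to evaluate the right side. Since $\theta^7=\theta^3\theta^4$ and
$\theta^{17}=\theta\,\theta^{16}$, formula \eqref{lac} shows that, modulo $2$,
\begin{align*}
t_7(a)&\equiv\#\{(k,l):\ a=3k^2+4l^2,\ k\text{ odd},\ \gcd(l,6)=1\},\\
t_{17}(b)&\equiv\#\{(u,v):\ b=u^2+16v^2,\ \gcd(uv,6)=1\},
\end{align*}
where all variables are positive. We need three cases.

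\smallskip
\noindent\underline{Case 1.} Let $a\equiv7\pmod{24}$ be prime. Since
$a\equiv1\pmod3$, there is exactly one representation $a=3k^2+w^2$ with $k,w>0$.
Reduction modulo $8$ shows that $k$ is odd and that $w=2l$ with $l$ odd. Also
$3\nmid l$. Hence $t_7(a)=1$.

\smallskip
\noindent\underline{Case 2.} Let $a$ be divisible by an odd prime
$\ell\equiv2\pmod3$, but not by $\ell^2$. As $-3$ is a non-residue modulo $\ell$,
a representation $a=3k^2+4l^2$ would force $\ell\mid k$ and $\ell\mid l$. This is
impossible, so $t_7(a)=0$.

\smallskip
\noindent\underline{Case 3.} Let $b\equiv17\pmod{24}$ be prime. There is exactly
one representation $b=u^2+w^2$ with $u,w>0$ and $u$ odd. Since $b\equiv1\pmod8$,
we have $w=4v$. Since $b\equiv2\pmod3$, we have $3\nmid uv$. Hence
$t_{17}(b)\equiv v\pmod2$. By a theorem of Gauss \cite[Theorem 4.23]{Cox}, a prime
congruent to $1$ modulo $4$ has the form $x^2+64y^2$ exactly when $2$ is a fourth
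power modulo that prime. Therefore
\begin{equation}\label{quartic}
t_{17}(b)=0\iff 2\text{ is a fourth power modulo }b .
\end{equation}

We can now prove \eqref{special}. If the prime $a$ divides a positive number
$b-24k^2$, then the quotient is congruent to $23$ modulo $24$, so $b>23a$. The
same holds with $a$ and $b$ interchanged. Hence the pair in \eqref{special} is
regular. The terms of \eqref{special} that are missing from \eqref{Sdef} have
negative argument, by \eqref{index}. So \eqref{special} follows from
\eqref{regular} and Cases 1 and 3.

\section{Counting values of prescribed parity}

We now prove Theorem \ref{main}. Throughout this section $x$ is large, and all
implied constants depend only on $T$.

We first construct four sets $A_0,A_1,B_0,B_1$ of integers in $(x/2,x]$, and a
constant $L$, with the following properties. Here $A=A_0\cup A_1$ and
$B=B_0\cup B_1$.
\begin{enumerate}
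\item[(i)] Each of the four sets has $\gg x/\log x$ elements.
\item[(ii)] We have $t_7(a)=i$ for $a\in A_i$, and $t_{17}(b)=i$ for $b\in B_i$.
\item[(iii)] The elements of $A$ lie in one class modulo $24T$ and are congruent
to $7$ modulo $24$. The elements of $B$ lie in one class modulo $24T$ and are
congruent to $17$ modulo $24$.
\item[(iv)] Every $z\in A\cup B$ is written as $z=hr$, with $r$ prime and
$h\le L$. If $z'$ lies in whichever of $A$, $B$ does not contain $z$, then
$\gcd(h,z'-24k^2)=1$ for all $k$.
\end{enumerate}

Fix a prime $\ell\equiv2\pmod3$ that does not divide $24T$, and put $L=\ell$.
By the Chinese remainder theorem there are integers $a_0,b_0$ prime to $24T\ell$
such that $a_0\equiv7$ and $b_0\equiv17\pmod{24}$, and such that $24b_0$ is a
quadratic non-residue modulo $\ell$. Within $(x/2,x]$, and with $r$ denoting a
prime, let
\begin{align*}
A_1&=\{r:\ r\equiv a_0\ (\mathrm{mod}\ 24T)\},\\
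A_0&=\{\ell r:\ \ell r\equiv a_0\ (\mathrm{mod}\ 24T)\},\\
B_i&=\{r:\ r\equiv b_0\ (\mathrm{mod}\ 24T\ell),\ t_{17}(r)=i\},\qquad i=0,1 .
\end{align*}
Property (iii) is clear, and (ii) follows from Cases 1 and 2 of \S3. For (iv),
observe that $\ell\mid b-24k^2$ would make $24b$ a square modulo $\ell$.

For $A_0$ and $A_1$, property (i) is the prime number theorem for arithmetic
progressions. For $B_0$ and $B_1$, let $F$ be the field of $(24T\ell)$th roots of
unity. It contains $\sqrt{-1}$ and $\sqrt2$. It does not contain $2^{1/4}$,
because $\Q(2^{1/4})$ is not Galois over $\Q$. Hence $F(2^{1/4})$ is Galois over
$\Q$ and quadratic over $F$. The automorphism of $F$ that corresponds to $b_0$
fixes $\sqrt{-1}$ and $\sqrt2$, since $b_0\equiv1\pmod8$. It has two extensions
to $F(2^{1/4})$. One fixes every fourth root of $2$, and the other changes the
sign of every fourth root of $2$. By \eqref{quartic}, the primes with these
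Frobenius elements have $t_{17}=0$ and $t_{17}=1$, respectively. Chebotarev's
density theorem now gives (i).

The rest of the proof uses only \eqref{regular} and (i)--(iv). It has three
steps.

\smallskip
\noindent\underline{Step 1.} \emph{All but $O(x^{3/2})$ pairs in $A\times B$ are
regular.}

Only values $k\le\sqrt x$ are relevant. For given $a$ and $k$, at most one $b$
satisfies $a+b=24k^2$. Next, suppose that $a=hr$ has a common factor with a
positive number $b-24k^2$. By (iv), $r$ divides $b-24k^2$. Since $r>x/(2L)$,
there are at most $2L$ such $b$ for given $a$ and $k$. The same argument applies
with $a$ and $b$ interchanged. Summing over $a$ (or $b$) and $k$ proves the
claim.

\smallskip
Call $m$ a \emph{mismatch} if $p(m)\not\equiv\eps(m)\pmod2$. Say that $m$
\emph{occurs} in $(a,b)$ if it is one of the arguments of $f$ in \eqref{Sdef}.

\smallskip
\noindent\underline{Step 2.} \emph{A mismatch occurs in $\gg x^2/(\log x)^2$ pairs
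of $A\times B$.}

Take $a\in A_1$, $a'\in A_0$, $b\in B_1$ and $b'\in B_0$, and put
\[
D_f=S_f(a,b)+S_f(a,b')+S_f(a',b)+S_f(a',b').
\]
If all four pairs are regular, then \eqref{regular} and (ii) give
\begin{equation}\label{Dp}
D_p\equiv\bigl(t_7(a)+t_7(a')\bigr)\bigl(t_{17}(b)+t_{17}(b')\bigr)\equiv1\pmod2 .
\end{equation}
On the other hand, replacing $b$ by $b'$ does not change the range of the first
sum in \eqref{Sdef}. By (iii), it changes each argument in that sum by a multiple
of $T$. So the four first sums in $D_\eps$ are equal in pairs. Replacing $a$ by
$a'$ shows in the same way that the four second sums are equal in pairs. Hence
\begin{equation}\label{De}
D_\eps\equiv0\pmod2 .
\end{equation}
By \eqref{Dp} and \eqref{De}, a mismatch occurs in one of the four pairs.

Let $R$ be the size of the smallest of our four sets. Choose distinct elements
$a_i\in A_1$, $a_i'\in A_0$, $b_i\in B_1$ and $b_i'\in B_0$ for $1\le i\le R$.
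The $R^2$ blocks $\{a_i,a_i'\}\times\{b_j,b_j'\}$ are disjoint. By Step 1, all but
$O(x^{3/2})$ of them consist of regular pairs. Since $R\gg x/\log x$, the claim
follows.

\smallskip
\noindent\underline{Step 3.} \emph{A given integer $m$ occurs in at most
$2L\sqrt x$ pairs of $A\times B$.}

Suppose that $m$ occurs in $(a,b)$. By \eqref{index},
\begin{equation}\label{occ}
24m-1=z\,(z'-24k^2),\qquad 0<24m-1\le x^2,
\end{equation}
where $\{z,z'\}=\{a,b\}$ and $k\le\sqrt x$. Write $z=hr$ as in (iv). Then $r$ is
a prime factor of $24m-1$ that exceeds $x/(2L)$. For $x>(2L)^3$ there are at most
two such factors, so there are at most $2L$ choices for $z$. The residue of $z$
modulo $24$ tells us whether $z=a$ or $z=b$. Finally, $m$, $z$ and $k$ determine
$z'$. This proves the claim.

\smallskip
By \eqref{occ}, every $m$ that occurs satisfies $1\le m\le x^2$. Steps 2 and 3
therefore show that the number of mismatches in $[1,x^2]$ is
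\[
\gg\frac{x^2}{(\log x)^2}\cdot\frac1{\sqrt x}=\frac{x^{3/2}}{(\log x)^2}.
\]
Taking $x=\sqrt X$ gives \eqref{mainbound}. The bounds for $\mathcal E(X)$ and
$\mathcal O(X)$ are the cases $\eps=1$ and $\eps=0$. \qed

\section{A variant for Klein's $j$-function}

Write $j-744=\sum_{N\ge-1}c_j(N)y^N$, where $y=e^{2\pi i\tau}$. Since $j=E_4^3/\Delta$
and $E_4\equiv1\pmod2$, we have $j\equiv\vartheta^{-1}\pmod2$, where
\[
\vartheta=y\prod_{m\ge1}(1-y^{8m})^3\equiv\sum_{k\text{ odd},\,k>0}y^{k^2}\pmod 2 .
\]
Thus $c_j(N)$ is even unless $N\equiv-1\pmod8$, and $c_j(8n-1)$ has the same
parity as the number of partitions of $n$ with parts in three colours. Lower
bounds of size $X^{1/2+o(1)}$ for the number of odd values are given in \cite{Za}
and \cite{BGS}.

\begin{theorem}\label{jthm}
Theorem \ref{main} remains true with $c_j(8n-1)$ in place of $p(n)$.
\end{theorem}

To prove this, define $U_a$ for odd $a$ by \eqref{Udef}, with $c_j$ in place of
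$c$. It is classical (see \cite{AKN}) that
\[
y^{-a}+\sum_{b\ge1}\ \sum_{d\mid\gcd(a,b)}\frac ad\,c_j(ab/d^2)\,y^b
\]
is a polynomial in $j$ with integer coefficients. So $U_a$ is a polynomial in
$\vartheta^{-1}$ over $\F_2$. Also, $\vartheta$ is $y$ times a series in $y^8$,
and $\vartheta^8=\sum_ky^{8k^2}$. Hence the proofs of \eqref{faber} and
\eqref{general} apply with $\vartheta$ in place of $\theta$ and $8$ in place of
$24$.

We make the same replacements in the definitions of $t_i$, of $S_f$ and of a
regular pair, and we take $\rho=3$. For regular pairs with $a\equiv3$ and
$b\equiv5\pmod8$ we obtain
\begin{equation}\label{jreg}
S_f(a,b)\equiv t_3(a)\,t_5(b)\pmod2,\qquad f(n)=c_j(8n-1).
\end{equation}
Since $\vartheta^3=\vartheta\,\vartheta^2$ and $\vartheta^5=\vartheta\,\vartheta^4$,
the numbers $t_3(a)$ and $t_5(b)$ count, modulo $2$, the representations
$a=k^2+2l^2$ and $b=k^2+4l^2$ with $k,l$ positive and odd. A prime
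$a\equiv3\pmod8$ has exactly one such representation, and so does a prime
$b\equiv5\pmod 8$. An integer divisible exactly once by a prime congruent to $7$
modulo $8$ has no representation of either kind, because $-1$ and $-2$ are
non-residues modulo that prime.

Fix distinct primes $\ell,\ell'\equiv7\pmod8$ that do not divide $T$. Choose
$a_0\equiv3$ and $b_0\equiv5\pmod8$, both prime to $8T\ell\ell'$, such that $8a_0$
is a non-residue modulo $\ell'$ and $8b_0$ is a non-residue modulo $\ell$. Within
$(x/2,x]$, and with $r$ denoting a prime, let
\begin{align*}
A_1&=\{r\equiv a_0\ (\mathrm{mod}\ 8T\ell')\}, &
A_0&=\{\ell r\equiv a_0\ (\mathrm{mod}\ 8T\ell')\},\\
B_1&=\{r\equiv b_0\ (\mathrm{mod}\ 8T\ell)\}, &
B_0&=\{\ell' r\equiv b_0\ (\mathrm{mod}\ 8T\ell)\}.
\end{align*}
These sets satisfy (i)--(iv) with $8,3,5$ in place of $24,7,17$ and with
$L=\max(\ell,\ell')$. Steps 1--3 of \S4, with \eqref{jreg} in place of
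\eqref{regular}, now prove Theorem \ref{jthm}. \qed

\section{Open questions}

The argument of \S3 also works with $\theta^{24d}$ in place of $\theta^{24}$,
where $d$ is a power of $2$. This shortens the sums in \eqref{general} by a factor
of about $\sqrt d$, and the right side then involves
\[
\sum_{0<i<24d}t_i(a)\,t_{24d-i}(b).
\]
To go beyond the exponent $3/4$ in this way, one would need to control this
expression when $d$ is a small power of $x$. We do not know how to do so.

Ono \cite{On96} and Radu \cite{Ra} proved that $p(n)$ takes both parities
infinitely often in every arithmetic progression. Does the bound of Theorem
\ref{main} hold within each progression? The terms of \eqref{special} are spread
over many residue classes, so our argument does not isolate one of them.

Finally, it would be interesting to have a combinatorial proof of
\eqref{special}. In view of \eqref{fixed}, it is natural to look for an
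involution on partitions of rank $0$, or on the self-pseudo-conjugate partitions
of \cite{BG}.

\appendix
\renewcommand{\thesection}{A}
\section*{Appendix A}
\setcounter{equation}{0}

Here we prove Proposition \ref{poly}. Let $\gamma=E_4/\eta^8$ be Weber's cube root
of $j$. We use the following classical facts \cite[\S12]{Cox}. The function
$\gamma$ is holomorphic on the upper half-plane and vanishes at $e^{2\pi i/3}$. It
is invariant under the principal congruence subgroup $\Gamma(3)$ and under
$S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. With
$y=e^{2\pi i\tau/3}$, its expansion is
\begin{equation}\label{gamma}
\gamma=y^{-1}\Bigl(1+240\sum_{m\ge1}\sigma_3(m)y^{3m}\Bigr)
\prod_{m\ge1}(1-y^{3m})^{-8}=\sum_{N\ge-1}g(N)y^N .
\end{equation}
The $g(N)$ are integers, and they vanish unless $N\equiv-1\pmod3$. Since
$(1-y^{3m})^8\equiv1-y^{24m}\pmod2$, we have $\gamma\equiv\theta^{-1}\pmod 2$. In
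other words,
\begin{equation}\label{gc}
g(N)\equiv c(N)\pmod2 .
\end{equation}

Let $\gcd(a,6)=1$, and let $\mathcal M$ be the set of matrices
\[
M=\begin{pmatrix}d&3v\\0&d'\end{pmatrix},\qquad dd'=a,\quad d>0,\quad 0\le v<d' .
\]
As $3$ is invertible modulo $d'$, this is a complete set of representatives for
the integer matrices of determinant $a$ under left multiplication by
$SL_2(\Z)$. Put
\[
\Phi(\tau)=\sum_{M\in\mathcal M}\gamma(M\tau).
\]
We substitute \eqref{gamma} and sum over $v$. Only the terms with $N=d'm$
survive, and we get
\begin{equation}\label{Phi}
\Phi=\sum_{dd'=a}d'\sum_m g(d'm)\,y^{dm}
=y^{-a}+\sum_{b\ge1}\ \sum_{d\mid\gcd(a,b)}\frac ad\,g(ab/d^2)\,y^b .
\end{equation}
Since $a$ is odd, \eqref{gc} shows that $\Phi$ reduces to $U_a$ modulo $2$. So it
is enough to prove that $\Phi\in\Z[\gamma]$.

For $M\in\mathcal M$ write $MS=WM'$, with $W\in SL_2(\Z)$ and $M'\in\mathcal M$.
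The map $M\mapsto M'$ permutes $\mathcal M$. Modulo $3$, both $M$ and $M'$ are
diagonal and invertible, so $W$ is antidiagonal. Since $W$ has determinant $1$,
this means that $W\equiv\pm S\pmod3$. Hence $\gamma(MS\tau)=\gamma(M'\tau)$, and
\begin{equation}\label{Sinv}
\Phi(-1/\tau)=\Phi(\tau).
\end{equation}

Next, if $g(d'm)\ne0$, then $dm\equiv a\cdot d'm\equiv-a\pmod3$. So all exponents
in \eqref{Phi} are congruent to $-a$ modulo $3$. Choose $e\in\{1,2\}$ with
$e\equiv-a\pmod3$. Then $\gamma^e\Phi$ is a Laurent series in
$y^3=e^{2\pi i\tau}$. By \eqref{Sinv} it is invariant under $SL_2(\Z)$, and it is
holomorphic on the upper half-plane. Therefore
\[
\gamma^e\Phi=\Pi(j)=\Pi(\gamma^3)
\]
for some polynomial $\Pi$. Evaluating at the zero of $\gamma$ gives $\Pi(0)=0$.
Thus $\Phi$ is a polynomial in $\gamma$. Both $\Phi$ and $\gamma=y^{-1}+\cdots$
have integer coefficients, so subtracting leading terms one at a time shows that
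this polynomial has integer coefficients. \qed

\end{document}
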